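\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=29mm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Exponential Convergence for Aggregation--Diffusion Equations\\ with General Attractive Kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
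For $m\ge2$ and a radial attractive kernel $W$, the equation $\partial_t\rho=\Delta\rho^m+\dv(\rho\nabla W*\rho)$ has at most one equilibrium of given mass and barycenter. Rates of convergence are hard to obtain because the free energy is not convex and the equilibrium has a free boundary. We show in every dimension $d\ge2$ that the equilibrium is nondegenerate and exponentially stable, with no convexity, homogeneity or positive definiteness assumed of the kernel. For long-range kernels, including Lipschitz kernels whose force decays like $|x|^{-\kappa}$ with $\kappa<3$, every compactly supported solution stays in a fixed ball and converges exponentially fast. No symmetry or smallness of the initial datum is needed. The rate comes from a spectral gap for the linearization of the fixed-point equation that defines the equilibrium.
\end{abstract}

\section{Introduction}

\paragraph{Synopsis.} We ask how fast solutions of the aggregation--diffusion equation
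\begin{equation}\label{pde}
\partial_t\rho=\Delta\rho^m+\dv(\rho\nabla V_\rho),\qquad V_\rho=W*\rho,
\end{equation}
approach equilibrium in $\R^d$ when $W$ is a general attractive kernel. We prove that the rate is exponential near equilibrium, and for all compactly supported data if the attraction has long range. The central step is to show that, although the free energy is not convex, translations are its only flat directions at the equilibrium.

\paragraph{Background.} Equation \eqref{pde} models populations that attract at a distance and resist crowding; see the survey \cite{CCY}. It is the Wasserstein gradient flow of the free energy $F$, which it dissipates at the rate $I$:
\[
F(\rho)=\int\frac{\rho^m}{m-1}+\frac12\int\rho V_\rho,\qquad I(\rho)=\int\rho\,|\nabla(p+V_\rho)|^2,\qquad p=\frac{m}{m-1}\rho^{m-1}.
\]
The equilibria are well understood. Carrillo, Hittmeir, Volzone and Yao \cite{CHVY} showed that they are radially decreasing up to translation. Delgadino, Yan and Yao \cite{DYY} showed that they are unique for $m\ge2$, and that uniqueness can fail for each $m\in(1,2)$.

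\paragraph{Rates.} Much less is known about the dynamics. For convex kernels, rates follow from displacement convexity \cite{CMV}. Kim and Yao \cite{KY} proved exponential convergence of radial solutions for the Newtonian kernel and its mollifications, by comparing mass functions. For the planar Newtonian kernel, \cite{CHVY} proves convergence without symmetry but with no rate. That paper raises the problem of rates and notes that the free boundary rules out a direct linearization.

For general kernels, Shu \cite{Shu1} obtained an algebraic rate on the line and remarked that a uniform bound on the support could make it exponential. In the plane, he proved tightness of radial solutions for forces as weak as $|x|^{-3+\eps}$ \cite{Shu2}. On the line, Di Francesco and Jaafra \cite{DJ} proved local asymptotic stability for $m=2$, and Deng \cite{Deng1} recently studied trapping of the support and quantitative convergence. Building on \cite{DYY}, Deng \cite{Deng2} also gave a quantitative stability estimate for the minimizer of $F$. We know of no published convergence rate for general attractive kernels in dimension $d\ge2$, even near equilibrium.

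\paragraph{Contributions.} Theorem~\ref{thm:rate} gives an exponential rate for every solution whose support stays bounded, and shows that the support does stay bounded near equilibrium. It needs no lower bound on the attraction. Theorem~\ref{thm:global} gives the support bound, and hence the rate, for all compactly supported data when the kernel has long range.

The key idea comes from the work of Gonz\'alez-Sanz, Nutz and Riveros Valdevenito \cite{GNR} on gradient descent for quadratically regularized optimal transport; see also \cite{GNR2}. Their optimal density is the positive part of a function of the potentials. They write increments of the positive part exactly through secant coefficients, which converge because the zero level set is negligible. Compactness then reduces the rate to an eigenvalue problem, whose critical case is settled by a sum of squares. Our equilibrium is a power of a positive part, $\rho_*\propto(C_*-W*\rho_*)_+^{1/(m-1)}$. We apply their scheme to this fixed-point equation, so that the free boundary evolution never has to be linearized.

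The eigenvalue problem requires a new argument. Nonradial modes are treated in the Perron--Frobenius manner familiar from nondegeneracy proofs such as \cite{Lenzmann}. Radial modes usually call for an ODE or a scaling identity, and a general kernel offers neither. We show that for $m\ge2$ every radial mode costs at least as much energy as an associated quadrupole mode (Lemma~\ref{lem:radial}). This comparison was suggested by the convex interpolation of \cite{DYY}.

Two further tools are borrowed. We pass from the spectral gap to the dissipation through a local log-Sobolev inequality, as \cite{MR} does for linear diffusion, using the perturbation argument of \cite{HS}. For confinement we use a variant of the continuous Steiner symmetrization in \cite{CHVY}, a technique applied to tightness in \cite{Shu1,Shu2}.

\paragraph{Organization.} The results are stated in Section~\ref{sec:main}, and Section~\ref{sec:prelim} records basic facts on solutions and equilibria. The spectral gap is proved in Section~\ref{sec:gap} and converted into a rate in Section~\ref{sec:rate}. Section~\ref{sec:conf} bounds the support for long-range kernels.

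\section{Problem statement and main results}\label{sec:main}

Fix $d\ge2$, $m\ge2$ and a mass $M>0$. The kernel always satisfies the following.

\begin{assumption}[Kernel]\label{as:kernel}
We have $W(x)=w(|x|)$ with $w\in C^\infty(0,\infty)$, the distribution $\Delta W$ is a locally finite measure, and for some $\beta\in[0,d-1]$,
\[
0<w'(r)\le C(1+r^{-\beta}),\qquad |w''(r)|\le C(1+r^{-d}),\qquad w_+(2r)\le C(1+w_+(r)).
\]
If $m=2$, we also require $\int(w(\infty)-W)\,dx\in(2,\infty]$.
\end{assumption}

The last condition ensures that an equilibrium exists. By Lemma~\ref{lem:ground} below, $F$ has a unique minimizer $\rho_*$ with mass $M$ and barycenter $0$. We write $E(\rho)=F(\rho)-F(\rho_*)$.

By a \emph{solution} we mean a nonnegative distributional solution $\rho\in L^\infty(\R^d\times(0,\infty))\cap C([0,\infty);L^1)$ of \eqref{pde} with $\rho^m\in L^2_{\rm loc}([0,\infty);H^1)$, such that $\rho_0$ has compact support, mass $M$ and barycenter $0$, and
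\begin{equation}\label{edi}
F(\rho_t)+\int_s^tI(\rho_\tau)\,d\tau\le F(\rho_s),\qquad 0\le s\le t.
\end{equation}
For the existence theory, see \cite{BRB} and \cite[Section~2.2]{CCY}. We do not use uniqueness.

\begin{theorem}[Exponential stability]\label{thm:rate}
Let $\rho$ be a solution.
\begin{enumerate}
\item[(i)] If $\bigcup_{t\ge0}\spt\rho_t$ is bounded, there are $C,\lambda>0$ such that
\begin{equation}\label{rate}
E(\rho_t)+\|\rho_t-\rho_*\|_{L^1}+\|\rho_t-\rho_*\|_{L^\infty}\le Ce^{-\lambda t},\qquad t\ge0.
\end{equation}
\item[(ii)] For all $R,K>0$ there is $\eps>0$ such that the hypothesis of (i) holds whenever $\spt\rho_0\subset B_R$, $\rho\le K$ and $E(\rho_0)\le\eps$.
\end{enumerate}
\end{theorem}

\begin{assumption}[Long range]\label{as:long}
We have $cr^{-\kappa}\le w'(r)\le Cr^{-\kappa}$ for $r\ge1$, where $c>0$ and
\[
0\le\kappa<3-\tfrac2d(\beta-1)_+ .
\]
\end{assumption}

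\begin{theorem}[Global exponential convergence]\label{thm:global}
Under Assumption~\ref{as:long}, every solution has uniformly bounded support and satisfies \eqref{rate}.
\end{theorem}

The proof runs as follows. The spectral gap (Proposition~\ref{prop:gap}) implies that near $\rho_*$ the energy $E$ is controlled by the dissipation and the distant mass (Proposition~\ref{prop:local}). On bounded sets this gives $E\le CI$, and Theorem~\ref{thm:rate} follows. The same local estimate closes a differential inequality for the second moment (Proposition~\ref{prop:moment}), which we then improve to a bound on the support.

\begin{remark}
Theorem~\ref{thm:global} covers $-(1+|x|^2)^{-s/2}$ for $0<s<2$ and $\log(1+|x|)$. It covers the power laws $|x|^k/k$ with $2-d\le k\le1$ and $k>-2d/(d+2)$, where $k=0$ means $\log|x|$. Any of these may be modified on a compact annulus, as long as $w$ stays smooth with $w'>0$. Short-range kernels, such as the Gaussian, exponential and Bessel kernels, are covered by Theorem~\ref{thm:rate}. For them we do not prove that the support of an arbitrary solution stays bounded. The constants in \eqref{rate} are not explicit and may depend on the solution.
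\end{remark}

\section{Preliminaries}\label{sec:prelim}

Given $\alpha\in(0,1)$ and $K$, let $\K$ be the set of compactly supported densities of mass $M$ with $\|\rho\|_{C^\alpha}\le K$ and $F(\rho)\le K$. The bounds on $w'$ and $w''$ give, as for the Newtonian potential,
\begin{equation}\label{schauder}
\|\nabla W*f\|_{C^1}\le C_\alpha(\|f\|_{L^1}+\|f\|_{C^\alpha}).
\end{equation}
A density $\rho\in\K$ is at least $\rho(x)/2$ within distance $(\rho(x)/2K)^{1/\alpha}$ of $x$. Hence
\begin{equation}\label{pointwise}
\rho(x)^{q+d/\alpha}\le C_q\int_{B_1(x)}\rho^q,\qquad q\ge1 .
\end{equation}

\begin{lemma}\label{lem:sol}
A solution conserves mass and barycenter. The following hold with constants depending on it only through upper bounds for $\|\rho\|_\infty$ and $F(\rho_0)$.
\begin{enumerate}
\item[(i)] If $\spt\rho_t\subset B_R$, then $\spt\rho_{t+h}\subset B_{R+C\sqrt h}$ for $0<h\le1$.
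\item[(ii)] There are $\alpha,K$ such that $\rho_t\in\K$ for all $t\ge1$.
\item[(iii)] There is $\eps_0>0$ with the following property. Let $\spt\rho_1\subset B_R$ and $b\in(0,1]$. Suppose that for $t\in[1,T]$ we have $\partial_rV_{\rho_t}\ge b$ on $\{R\le|x|\le R+1\}$ and $p_t\le\eps_0b^2$ on $\partial B_R$. Then $\spt\rho_t\subset B_{R+1/2}$ for $t\in[1,T]$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assumption~\ref{as:kernel} gives $|\nabla V_{\rho_t}|+|\Delta V_{\rho_t}|\le K_1$ for some $K_1\ge1$. Regard $V=V_{\rho_t}$ as given. The porous medium equation with such a drift obeys the comparison principle and (i); see \cite{BH} and \cite[proof of Theorem~3.1]{KY}. Its bounded solutions satisfy interior H\"older estimates \cite{KZ}, which gives (ii). Testing with $1$ and $x$ gives the conservation laws.

For (iii), let $\eps_0=1/(4mK_1)$ and $\bar p=(\eps_0b^2-\frac b2(|x|-R))_+$ on $\{|x|\ge R\}$. Where $\bar p>0$, we have $|x|<R+\frac14$, $\Delta\bar p\le0$ and
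\[
(m-1)\bar p\,(\Delta\bar p+\Delta V)+|\nabla\bar p|^2+\nabla\bar p\cdot\nabla V\le\tfrac{b^2}4+\tfrac{b^2}4-\tfrac{b^2}2=0 .
\]
The density with pressure $\bar p$ has continuous flux across its free boundary, so it is a stationary weak supersolution. Comparison on $\{|x|>R\}$ proves the claim.
\end{proof}

Put $\gamma=1/(m-1)\in(0,1]$. For $r\ge0$ and $s\in\R$, define
\[
U(r)=\frac{r^m}{m-1},\quad G(s)=\Big(\frac{m-1}{m}s_+\Big)^{\gamma},\quad U^*(s)=\int_{-\infty}^sG,\quad D(r,s)=U(r)+U^*(s)-rs .
\]
By Young's inequality $D\ge0$, with equality exactly when $r=G(s)$.

For a unit vector $e$, let $H_e=\{x\cdot e>0\}$ and let $\bar y$ be the reflection of $y$ in $\partial H_e$. If $f$ is odd under this reflection, then
\begin{equation}\label{reflect}
W*f(x)=-\int_{H_e}k_e(x,y)f(y)\,dy,\qquad k_e(x,y):=W(x-\bar y)-W(x-y).
\end{equation}
Since $w'>0$, the kernel $k_e$ is strictly positive on $H_e\times H_e$.

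\begin{lemma}\label{lem:ground}
\begin{enumerate}
\item[(i)] Up to translation, $F$ has a unique minimizer $\rho_*$ of mass $M$. It is radially decreasing with support $\bar B_{R_*}$, and $\rho_*=G(\theta)$ with $\theta=C_*-V_*$ and $V_*=W*\rho_*$.
\item[(ii)] We have $V_*\in C^2$, $V_*'(r)>0$ for $r>0$, and $V_*''(0)>0$.
\item[(iii)] Let $(\rho_n)\subset\K$ be tight, with $I(\rho_n)\to0$ or $E(\rho_n)\to0$. Then a subsequence converges in $L^1$ and uniformly to a translate of $\rho_*$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a bounded density \emph{stationary} if $\rho^m\in H^1_{\rm loc}$, $\nabla\rho^m=-\rho\nabla V_\rho$ and $\int w_+(1+|x|)\rho<\infty$. We use two published results. Stationary densities are radially decreasing up to translation \cite[Theorem~2.2]{CHVY}. For $m\ge2$ they are compactly supported, and there is at most one of each mass up to translation \cite{DYY}.

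(i) If $w(\infty)=\infty$, a minimizer exists by \cite[Section~3]{CHVY}. Otherwise normalize $w(\infty)=0$ and argue in the standard way (cf.\ \cite{Bed}). Riesz's inequality and Helly's theorem give a radially decreasing minimizer among densities of mass at most $M$. The minimum is negative, as one sees by spreading out a fixed density. For $s>1$, the map $\rho\mapsto\rho(\cdot/s)$ multiplies the mass and $\int U(\rho)$ by $s^d$. It multiplies the negative interaction energy by at least $s^d$, because $\rho*\rho$ is radially decreasing. So the minimizer has mass $M$.

Any minimizer satisfies the Euler--Lagrange equation $\rho=G(C-V_\rho)$. It is bounded, by iterating Young's convolution inequality, and hence stationary. The quoted results give (i).

(ii) The density $G(\theta)$ is H\"older continuous, so $V_*\in C^2$. Formula \eqref{reflect} applied to the measure $\partial_e\rho_*$ gives $\partial_eV_*>0$ on $H_e$. Also $\Delta V_*(0)=\int w'(|y|)|\nabla\rho_*|>0$.

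(iii) By tightness and Arzel\`a--Ascoli, a subsequence converges in $L^1$ and uniformly to some $\rho$. Fatou's lemma gives $F(\rho)\le\liminf F(\rho_n)$, which settles the case $E(\rho_n)\to0$. It also gives $\int w_+(1+|x|)\rho<\infty$. If $I(\rho_n)\to0$, then $\nabla\rho_n^m+\rho_n\nabla V_{\rho_n}\to0$ in $L^2$, so $\rho$ is stationary.
\end{proof}

From now on $R_1=R_*+1$, $B=B_{R_1+1}$, and we use two weights on $B$:
\[
a=G'(\theta)\mathbf 1_{\{\theta>0\}},\qquad A=|\theta|^{\gamma-1}.
\]
We have $a\le CA$ and $\nabla\rho_*=-a\nabla V_*$. By Lemma~\ref{lem:ground}(ii), $|\theta(x)|$ is comparable to $||x|-R_*|$ on $B$. Thus $A$ is an integrable function of the radius, bounded away from $\partial B_{R_*}$.

\section{Spectral gap of the linearized fixed-point map}\label{sec:gap}

The function $\theta$ solves $\theta=C_*-W*G(\theta)$. Linearizing the right-hand side at fixed mass leads to the space $L^2_0(a)=\{z\in L^2(B_{R_*},a\,dx):\int az=0\}$ and the operator
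\[
\LL z=-\operatorname{proj}\big(W*(az)\big),
\]
where $\operatorname{proj}$ subtracts the $a$-weighted mean. Since $a\,\partial_iV_*=-\partial_i\rho_*$, the operator $\LL$ is the identity on the space of translation modes $\mathcal T=\operatorname{span}\{\partial_1V_*,\dots,\partial_dV_*\}$.

\begin{proposition}\label{prop:gap}
The operator $\LL$ is compact and self-adjoint on $L^2_0(a)$. Its spectrum on $\mathcal T^\perp$ lies in $(-\infty,1-c]$ for some $c>0$. In particular, $\LL z=z$ only for $z\in\mathcal T$.
\end{proposition}

We work with the quadratic form
\[
Q(z)=\langle z-\LL z,z\rangle=\int az^2+\mathcal W(az,az),\qquad \mathcal W(f,g):=\iint W(x-y)f(x)g(y)\,dx\,dy .
\]
Compactness reduces the claim to the positivity of $Q$. On odd functions $Q$ is a sum of squares, which handles all nonradial modes. Radial modes are then compared with nonradial ones.

\begin{lemma}\label{lem:compact}
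The map $z\mapsto W*(Az\mathbf 1_B)$ is compact on $L^2(B,A\,dx)$, and the integrals defining its quadratic form converge absolutely. The same holds with $a$ in place of $A$.
\end{lemma}

\begin{proof}
On bounded sets, $|W(x)|\le C|x|^{3/2-d}$. So the integral of $|W(x-\cdot)|$ over $\partial B_r\cap B_\eps(x)$ is at most $C\eps^{1/2}$, uniformly in $x\in B$ and $r\ge R_*/2$. As $A$ is integrable in $r$ and bounded on $B_{R_*/2}$,
\[
\sup_{x\in B}\int_{B\cap B_\eps(x)}|W(x-y)|A(y)\,dy\to0\qquad\text{as }\eps\to0 .
\]
By Schur's test, the part $|x-y|<\eps$ of the kernel has vanishing operator norm. The rest of the kernel is bounded, and hence Hilbert--Schmidt for the finite measure $A\,dx$. The same proof applies to $a\le CA$.
\end{proof}

Let $\mathcal R$ be the radial functions in $L^2_0(a)$, and let $\mathcal N=(\mathcal R\oplus\mathcal T)^\perp$. Since $\LL$ is self-adjoint and commutes with orthogonal transformations, it leaves both spaces invariant.

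\begin{lemma}\label{lem:nonradial}
We have $Q(z)>0$ for all nonzero $z\in\mathcal N$.
\end{lemma}

\begin{proof}
First let $z\in L_0^2(a)$ be odd under the reflection in $\partial H_e$, and put $h=\partial_eV_*$. By \eqref{reflect}, $h(x)=\int_{H_e}k_e(x,y)(ah)(y)\,dy$. Expanding the square therefore gives
\[
Q(z)=\iint_{H_e\times H_e}k_e(x,y)\,(ah)(x)\,(ah)(y)\Big(\frac{z(x)}{h(x)}-\frac{z(y)}{h(y)}\Big)^2dx\,dy .
\]
So $Q(z)>0$ unless $z$ is a multiple of $h$.

Now let $z\in\mathcal N$ satisfy $\LL z=\mu z$ with $\mu\ge1$. For each $e$, the odd part of $z$ lies in $\mathcal N$ and solves the same equation, so $Q\le0$ on it. It thus belongs to $\mathcal T\cap\mathcal N=\{0\}$. Hence $z$ is invariant under all reflections, so it is radial, and $z=0$. The claim follows from the spectral theorem for compact operators.
\end{proof}

\begin{lemma}\label{lem:radial}
For each nonzero $z\in\mathcal R$ there are $z_{ij}\in\mathcal N$, $1\le i,j\le d$, not all zero, with
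\[
\sum_{i,j}Q(z_{ij})\le\Big(1-\frac1d\Big)Q(z).
\]
\end{lemma}

\begin{proof}
Let $f=az$, extended by zero. Let $\bar f(r)$ be its average over $B_r$, and put $g=f-\bar f$. Then $r\bar f'=d\,g$. Since $\int f=0$, we have $\bar f(r)=0$ for $r\ge R_*$. In particular $g\neq0$, as otherwise $\bar f$ and $f$ would vanish.

The function $\bar f$ is in $L^2$, by Hardy's inequality near the origin and by continuity elsewhere. The weight $1/a=m\rho_*^{m-2}$ is bounded on $B_{R_*}$, so $\int g^2/a<\infty$. Define
\[
T_{ij}=g\,\Big(\frac{x_ix_j}{|x|^2}-\frac{\delta_{ij}}d\Big),\qquad z_{ij}=T_{ij}/a .
\]
Each $z_{ij}$ is even and has zero mean on spheres, so $z_{ij}\in\mathcal N$. Also $\sum T_{ij}^2=(1-1/d)g^2$.

We first compare the interaction terms. The vector field $X=x\bar f(|x|)/d$ lies in $W^{1,1}$ and has compact support. It satisfies $\dv X=f$ and $\partial_iX_j=T_{ij}+\delta_{ij}f/d$. Moreover,
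\[
\sum_{i,j}\mathcal W(\partial_iX_j,\partial_jX_i)=\mathcal W(\dv X,\dv X),
\]
because the two sides integrate $W$ against correlation functions with the same Fourier transform. Since $T$ is traceless, this reads
\begin{equation}\label{quad1}
\sum_{i,j}\mathcal W(T_{ij},T_{ij})=\Big(1-\frac1d\Big)\mathcal W(f,f).
\end{equation}

For the local terms, note that $(r^d\bar f^2)'=d\,r^{d-1}(f^2-g^2)$, and that $r^d\bar f^2$ tends to zero at $r=0$ and $r=R_*$. Because $m\ge2$, the weight $1/a$ is nonincreasing in $r$. Integration by parts gives
\begin{equation}\label{quad2}
\int_{B_{R_*}}\frac{f^2-g^2}{a}=-|B_1|\int_0^{R_*}\Big(\frac1a\Big)'r^d\bar f^2\,dr\ge0 .
\end{equation}
Combining \eqref{quad1} and \eqref{quad2} proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:gap}]
The operator is symmetric, and compact by Lemma~\ref{lem:compact}. By Lemmas~\ref{lem:nonradial} and~\ref{lem:radial}, $Q$ is positive definite on each of the invariant spaces $\mathcal N$ and $\mathcal R$. So all eigenvalues on $\mathcal T^\perp=\mathcal N\oplus\mathcal R$ are less than $1$, and they can accumulate only at $0$.
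\end{proof}

\section{Proof of exponential convergence}\label{sec:rate}

We first show that the dissipation controls the error in the fixed-point equation. The spectral gap then turns this error into a bound on $E$.

\begin{lemma}\label{lem:lsi}
Let $\rho_n\in\K$ converge to $\rho_*$ in $L^1$, and let $R>R_1$. There are constants $c_n$ such that $\zeta_n:=c_n-W*(\rho_n-\rho_*)$ tends to $0$ uniformly on $B_R$, and for large $n$,
\begin{align}
\int_{B_R}D(\rho_n,\theta+\zeta_n)&\le C_R\,I(\rho_n),\label{lsi}\\
\int_{R_1<|x|<R}\rho_n&\le C_R\,I(\rho_n).\label{annulus}
\end{align}
The constant $C_R$ does not depend on the sequence.
\end{lemma}

\begin{proof}
We use the generalized log-Sobolev inequality on a ball $B'$. If $\sigma\ge0$ and $b\in\R$ satisfy $\int_{B'}G(b-|y|^2/2)=\int_{B'}\sigma>0$, then
\begin{equation}\label{otto}
\int_{B'}D\big(\sigma,b-\tfrac12|y|^2\big)\le\frac12\int_{B'}\sigma\,\big|\nabla\big(U'(\sigma)+\tfrac12|y|^2\big)\big|^2 .
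\end{equation}
This is the energy--slope inequality for the $1$-displacement convex functional $\int(U(\sigma)+\frac12|y|^2\sigma)$; see \cite{Otto} and \cite[Sections~2.4 and~10.4]{AGS}. We change variables to make our potential quadratic.

Let $V_n=V_{\rho_n}-V_{\rho_n}(0)+V_*(0)$. By interpolation $\rho_n\to\rho_*$ in $C^{\alpha/2}$, so \eqref{schauder} gives $V_n\to V_*$ in $C^2(\bar B_{R+2})$. By Lemma~\ref{lem:ground}(ii), for large $n$ there is a critical point $x_n\to0$ of $V_n$ with
\[
(x-x_n)\cdot\nabla V_n(x)\ge c|x-x_n|^2,\qquad|\nabla V_n(x)|\le C|x-x_n|\qquad\text{on }B_{R+2}.
\]
The set $\Omega_n=\{x\in B_{R+2}:V_n(x)<V_*(R+1)\}$ is star-shaped about $x_n$ and satisfies $B_R\subset\Omega_n\Subset B_{R+2}$. The function $v_n=(2V_n-2V_n(x_n))^{1/2}$ is comparable to $|x-x_n|$. Its gradient is bounded, and its derivative along rays from $x_n$ is bounded below. Hence
\[
\Phi_n(x)=v_n(x)\frac{x-x_n}{|x-x_n|}
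\]
maps $\Omega_n$ bijectively onto a ball. In a polar frame its differential is triangular, with diagonal entries $\partial_rv_n$ and $v_n/|x-x_n|$. So the differential and its inverse are bounded uniformly in $n$.

Apply \eqref{otto} to $\sigma=\rho_n\circ\Phi_n^{-1}$ and change variables back. Both integrands are nonnegative, so the Jacobian $J_n$ only affects the constant. We obtain
\[
\int_{\Omega_n}D(\rho_n,b_n-V_n)\le C\,I(\rho_n),\qquad\text{where}\quad\int_{\Omega_n}\big(G(b_n-V_n)-\rho_n\big)J_n=0 .
\]
We know that $\rho_n\to G(C_*-V_*)$ and $V_n\to V_*$ uniformly. As $G$ is nondecreasing, and strictly increasing on $(0,\infty)$, the last identity forces $b_n\to C_*$. Thus $\zeta_n=b_n-V_n-\theta$ tends to zero and satisfies \eqref{lsi}.

On the annulus in \eqref{annulus} we have $\theta+\zeta_n\le\theta(R_1)/2<0$ for large $n$. Since $D(r,s)\ge|s|r$ for $s\le0$, \eqref{annulus} follows.
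\end{proof}

Following \cite{GNR}, we express increments of the nonlinearity through secant weights. For $s\ne0$, define $a_s$ on $B$ by
\[
U^*(\theta+s)-U^*(\theta)-sG(\theta)=\tfrac12a_ss^2,
\]
and set $a_0=a$. Considering $|s|\le|\theta|/2$ and $|s|>|\theta|/2$ separately gives $|G(\theta+s)-G(\theta)|\le CA|s|$. Therefore
\begin{equation}\label{secant}
0\le a_s\le CA\quad\text{for all }s,\qquad a_s\to a\ \text{ as }s\to0\text{ off the null set }\{\theta=0\}.
\end{equation}
By the definition of $D$,
\begin{equation}\label{expand}
0\le D(\rho,\theta+s)=D(\rho,\theta)-s(\rho-\rho_*)+\tfrac12a_ss^2 .
\end{equation}
Using $a_s\le CA$ and optimizing in $s$, we get
\begin{equation}\label{coercive}
(\rho-\rho_*)^2\le CA\,D(\rho,\theta)\quad\text{on }B .
\end{equation}

\begin{proposition}\label{prop:local}
Let $k\in[0,1]$ be such that $w(r)\le Cr^k$ for $r\ge1$; the value $k=1$ always qualifies. If $\rho_n\in\K$ converges to $\rho_*$ in $L^1$, then
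\[
E(\rho_n)=O\big(I(\rho_n)+\tau_n\big),\qquad\tau_n:=\int_{|x|>R_1}|x|^k\rho_n .
\]
\end{proposition}

\begin{proof}
The barycenter of $\rho_n\mathbf 1_{B_{R_1}}$ tends to zero. Translate $\rho_n$ so that this point is the origin, keeping the original value of $\tau_n$. Put $f_n=(\rho_n-\rho_*)\mathbf 1_B$, $\sigma_n=\rho_n\mathbf 1_{B^c}$ and $H_n=\int_BD(\rho_n,\theta)$. Then $H_n\to0$ and
\begin{equation}\label{constraints}
\int|x|^k\sigma_n+\Big|\int f_n\Big|+\Big|\int xf_n\Big|\le C\tau_n,\qquad\int_B f_n^2/A\le CH_n,
\end{equation}
the last bound by \eqref{coercive}. Expanding $F$ around $\rho_*$ gives
\[
E(\rho_n)=\int_{\R^d} D(\rho_n,\theta)+\tfrac12\mathcal W(f_n+\sigma_n,f_n+\sigma_n).
\]
Lemma~\ref{lem:compact} gives $\mathcal W(f_n,f_n)\le CH_n$. By the growth bound on $w$, the integral over $B^c$ and the terms containing $\sigma_n$ are at most $C\tau_n$. So it suffices to show that $H_n=O(I(\rho_n)+\tau_n)$.

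Suppose instead that $H_n>0$ and $I(\rho_n)+\tau_n=o(H_n)$ along a subsequence. Set $\eps_n=H_n^{1/2}$ and $u_n=f_n/\eps_n$. By \eqref{constraints} we may assume $u_n\rightharpoonup u$ in $L^2(B,A^{-1}dx)$, with $\int u=0$ and $\int xu=0$. By Lemma~\ref{lem:compact}, $W*u_n\to W*u$ strongly in $L^2(A):=L^2(B,A\,dx)$.

Up to an additive constant, $W*\sigma_n$ is $O(\tau_n^{1/2})$ in $L^2(A)$. Indeed, the part of $\sigma_n$ outside $B_{R_1+2}$ generates a potential with gradient $O(\tau_n)$ on $B$. The other part generates a potential that is $O(\tau_n)$ on $B_{R_1}$. By Young's inequality it is $O(\tau_n^{1/2})$ in $L^2(B\setminus B_{R_1})$, where $A$ is bounded.

Take $\zeta_n$ from Lemma~\ref{lem:lsi} for the ball $B$. We have shown that $z_n:=\zeta_n/\eps_n$ equals $c_n'-W*u+o(1)$ in $L^2(A)$ for some constants $c_n'$. For bounded $g$, integrating \eqref{expand} gives
\begin{equation}\label{var}
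1-\int(z_n+g)u_n+\frac12\int_Ba_{\zeta_n+\eps_ng}\,(z_n+g)^2\ge0 .
\end{equation}
For $g=0$ the left side tends to zero, by \eqref{lsi}. Since $a_{\zeta_n}\ge c>0$ on $B_{R_*/2}$, this shows that $(c_n')$ is bounded. Along a subsequence, $z_n\to z=c'-W*u$ in $L^2(A)$.

By \eqref{secant} and dominated convergence, we can pass to the limit in \eqref{var}:
\[
1-\int(z+g)u+\frac12\int a(z+g)^2\ge0\quad\text{for all bounded $g$, with equality for }g=0 .
\]
The first-order condition at $g=0$ is $u=az$, and the equality then reads $\int az^2=2$. Thus $z\in L^2_0(a)$ and $\LL z=z$. By Proposition~\ref{prop:gap}, $z=v\cdot\nabla V_*$ on $B_{R_*}$ for some $v\in\R^d$, so $u=-v\cdot\nabla\rho_*$. But then $0=\int xu=Mv$, which contradicts $\int az^2=2$.
\end{proof}

\begin{corollary}\label{cor:PL}
For each $R$ there is $C$ such that $E(\rho)\le C\,I(\rho)$ for all $\rho\in\K$ supported in $B_R$.
\end{corollary}

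\begin{proof}
Otherwise there are such $\rho_n$ with $E(\rho_n)>nI(\rho_n)$. Then $I(\rho_n)\to0$. By Lemma~\ref{lem:ground}(iii), after a translation and an enlargement of $R$, we may assume $\rho_n\to\rho_*$. Now $\tau_n=O(I(\rho_n))$ by \eqref{annulus}, and Proposition~\ref{prop:local} gives a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
(i) Corollary~\ref{cor:PL} and \eqref{edi} give $E(\rho_t)\le Ce^{-2ct}$. So $\rho_t\to\rho_*$ by Lemma~\ref{lem:ground}(iii) and conservation of the barycenter. For a $1$-Lipschitz function $\varphi$, the equation and \eqref{edi} yield
\[
\Big|\int\varphi(\rho_t-\rho_*)\Big|\le\int_t^\infty\sqrt{MI(\rho_s)}\,ds\le\sum_{j\ge0}\sqrt{ME(\rho_{t+j})}\le Ce^{-ct}.
\]
Testing with a mollifier of width $\eps$ gives $\|\rho_t-\rho_*\|_\infty\le C\eps^\alpha+C\eps^{-d-1}e^{-ct}$ for $t\ge1$. Optimizing in $\eps$ proves \eqref{rate}, as the supports are bounded.

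(ii) Assume $E(\rho_0)\le1$. By Lemma~\ref{lem:sol}, the class $\K$, the number $\eps_0$ and a radius $R'>R_*$ with $\spt\rho_1\subset B_{R'}$ can be chosen in terms of $R$ and $K$. Fix $b\in(0,1]$ with $V_*'\ge2b$ on $[R',R'+1]$.

Let $\eps$ be small. By Lemma~\ref{lem:ground}(iii) and \eqref{schauder}, every centered density in $\K$ with support in $\bar B_{R'+1}$ and $E\le\eps$ satisfies the two bounds of Lemma~\ref{lem:sol}(iii) at radius $R'$. So the support of $\rho_t$ lies in $B_{R'+1/2}$ for as long as it has stayed in $\bar B_{R'+1}$. By Lemma~\ref{lem:sol}(i), it never leaves.
\end{proof}

\section{Confinement for long-range kernels}\label{sec:conf}

Let Assumption~\ref{as:long} hold. We bound the second moment, then the pressure at infinity, and finally the support. Put $(\bar\kappa,k)=(\kappa,0)$ if $\kappa>1$, and $(\bar\kappa,k)=(1,1)$ otherwise. In both cases
\[
w'(r)\ge cr^{-\bar\kappa}\quad\text{and}\quad w(r)\le Cr^k\quad\text{for }r\ge1,\qquad\bar\kappa+k<3 .
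\]
Let $R_2=2R_1$ and $\psi(s)=\frac12(|s|-R_2)_+^2$. Let $\Psi(z)$ be the average of $\psi(z\cdot e)$ over unit vectors $e$, so that $\Psi(z)\ge c|z|^2$ for $|z|\ge4R_2$. Abbreviating $\rho(x)\rho(y)\,dx\,dy$ by $\rho\rho$, define
\[
Z=\frac12\iint\Psi(x-y)\rho\rho,\qquad\delta(r)=\iint_{|x-y|>r}\rho\rho,\qquad g(r)=\iint_{|x-y|>r}|x-y|^{1-\bar\kappa}\rho\rho,
\]
and write $\delta=\delta(R_2)$. These quantities are translation invariant. A centered density has second moment at most $C(1+Z)$. Along a solution, for a.e.\ $t$,
\[
\frac{d}{dt}Z(\rho_t)=\mathcal A(\rho_t),\qquad\mathcal A(\rho):=-\int\rho\,\nabla(p+V_\rho)\cdot\nabla(\Psi*\rho).
\]

\begin{lemma}\label{lem:chord}
For $\rho\in\K$ with $I(\rho)<\infty$ and $L\ge4R_2$,
\[
\mathcal A\le CL\sqrt{\delta I}+CL^{\bar\kappa-3}g(L/4)-c\,g(6L).
\]
\end{lemma}

\begin{proof}
Fix a unit vector $e$ and let $\varphi(s)=\int\psi'(s-y\cdot e)\rho(y)\,dy$. Then
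\begin{equation}\label{phi}
0\le\varphi'\le M,\qquad\int\varphi'(x\cdot e)\rho\le\delta,\qquad\varphi(s)-\varphi(s')\ge M(s-s'-2R_2)\quad\text{for }s\ge s'.
\end{equation}
Equip $\mathcal H=\{(x,h):0<h<\rho(x)\}$ with Lebesgue measure. Then $\mathcal A$ is the average over $e$ of
\[
\mathcal A_e=-\int_{\mathcal H}\varphi(x\cdot e)\,\partial_e(p+V_\rho)(x).
\]
The \emph{chord} of $(x,h)$ is the component of $\{\rho>h\}\cap(x+\R e)$ containing $x$. Call it short if its length is at most $L$, and long otherwise. Let $\xi(x,h)$ be the $e$-coordinate of the midpoint of the chord if it is short, and $\xi(x,h)=x\cdot e$ if it is long.

On a short chord $J$ we have $\int_J|\varphi-\varphi(\xi)|^2\le L^2\int_J\varphi'^2$. By Cauchy--Schwarz and \eqref{phi},
\[
\mathcal A_e\le L\sqrt{M\delta I}-\int_{\mathcal H}\varphi(\xi)\,\partial_ep-\int_{\mathcal H}\varphi(\xi)\,\partial_eV_\rho .
\]

\emph{The pressure term.} Since $I<\infty$, the pressure is absolutely continuous on the closure of almost every chord. It equals $U'(h)$ at both ends. So short chords contribute nothing, while a long chord $J$ contributes
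\[
\int_J\varphi'\,(p-U'(h))\le M\int_Jp\le C\int_J\rho .
\]
Here we used $m\ge2$. A long chord through $x$ contains $x+se$ or $x-se$ for each $s\in(L/4,L/2)$. Hence the levels $h$ at which the chord of $(x,h)$ is long have measure at most $\rho(x+se)+\rho(x-se)$. After averaging over $s$ and $e$, the pressure term is at most
\[
CL^{-d}\iint_{L/4<|x-y|<L/2}\rho\rho\le CL^{\bar\kappa-1-d}g(L/4)\le CL^{\bar\kappa-3}g(L/4).
\]

\emph{The interaction term.} Since $\partial_eW$ is odd,
\begin{equation}\label{pair}
\int_{\mathcal H}\varphi(\xi)\,\partial_eV_\rho=\frac12\iint_{\mathcal H\times\mathcal H}\big(\varphi(\xi)-\varphi(\xi')\big)\,\partial_eW(x-x').
\end{equation}
Partition $\mathcal H$ into cells: each short chord is a cell, and each remaining point is a cell. Take two cells on different lines, and let $Y$ be the difference of their midpoints, so that $Y\cdot e=\xi-\xi'$. If $x,x'$ are independent and uniform on the two cells, then $x-x'=Y+\zeta e$ with $|\zeta|\le L$. The law of $\zeta$ is symmetric and unimodal, hence a mixture of uniform laws on intervals $[-b,b]$ with $b\ge0$. The average of $\partial_eW(Y+\zeta e)$ over such an interval is
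\[
\frac{W(Y+be)-W(Y-be)}{2b},
\]
or $\partial_eW(Y)$ if $b=0$. It has the sign of $\xi-\xi'$. As $\varphi$ is nondecreasing, each pair of cells contributes a nonnegative amount to \eqref{pair}.

We may therefore discard the pairs with $|\xi-\xi'|<2L$. For the others, $z=x-x'$ has $z\cdot e$ of the same sign as $\xi-\xi'$, so the integrand is pointwise nonnegative. These pairs include all points with $|z\cdot e|\ge3L$, and there $|\varphi(\xi)-\varphi(\xi')|\ge M|z\cdot e|/3$ by \eqref{phi}. Thus \eqref{pair} is at least
\[
\frac M6\iint_{|z\cdot e|\ge3L}w'(|z|)\frac{(z\cdot e)^2}{|z|}\,\rho\rho .
\]
The average of this over $e$ is at least $c\,g(6L)$.
\end{proof}

The negative term in Lemma~\ref{lem:chord} only sees distant pairs. The results of Section~\ref{sec:rate} show that there are enough of them when the dissipation is small. A subscript $n$ denotes evaluation at $\rho_n$.

\begin{lemma}\label{lem:far}
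Let $\rho_n\in\K$ satisfy $\delta_n>0$ and $I_n/\delta_n\to0$. Along a subsequence, there are $r_n\to\infty$ and $C$ such that
\[
\delta_n\le C\delta_n(r_n),\qquad E_n\le C\delta_n^{1-k/2}(Z_n+\delta_n)^{k/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $\ell_j=\lim_n\delta_n(j)$ exists for each integer $j\ge1$. If $\inf_j\ell_j>0$, both claims follow by a diagonal choice of $r_n$, since $\delta_n$ and $E_n$ are bounded.

Otherwise $\ell_j\to0$. Then for some $j_0$ and large $n$, a ball of radius $j_0$ carries mass $M/2$, and the mass at distance more than $j$ from this ball is at most $2\delta_n(j)/M$. So the sequence is tight up to translations. By Lemma~\ref{lem:ground}(iii), we may assume $\rho_n\to\rho_*$ in $L^1$.

Let $\mu_n(r)=\int_{|x|>r}\rho_n$. We have $\delta_n\le2M\mu_n(R_1)$, so $I_n=o(\mu_n(R_1))$. For fixed $r$ and large $n$, \eqref{annulus} then gives
\[
\delta_n(r)\ge\tfrac M2\mu_n(r+R_1)\ge\tfrac M4\mu_n(R_1)\ge\tfrac18\delta_n .
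\]
A diagonal choice of $r_n$ proves the first claim. Taking $r=R_2$ shows $\mu_n(R_1)\le C\delta_n$. Pairing distant points with the mass in $B_{R_1}$, we also get $\int_{|x|>R_1}|x|^2\rho_n\le C(Z_n+\delta_n)$. The second claim follows from Proposition~\ref{prop:local} and H\"older's inequality.
\end{proof}

\begin{proposition}\label{prop:moment}
There are $\vartheta\in(0,1)$ and $C$ such that
\begin{equation}\label{ode}
\mathcal A\le C\,(1+Z/E)^{\vartheta}\,I
\end{equation}
for all $\rho\in\K$ with $E>0$ and $I<\infty$. Consequently, every solution has uniformly bounded second moment.
\end{proposition}

\begin{proof}
Since $\bar\kappa+k<3$, we can fix $\eta>0$ so small that
\[
\vartheta:=\frac{\bar\kappa-1+3\eta}{(2-\eta)(1-k/2)}\in(0,1).
\]
Suppose that $\rho_n$ violates \eqref{ode} with $C=n$. Lemma~\ref{lem:chord} with $L=4R_2$ gives $nI_n<\mathcal A_n\le C(I_n+\delta_n)$. So Lemma~\ref{lem:far} applies. Take $n$ large and drop the subscript.

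As $\sum_{j\ge0}(2^jr_n)^{-\eta}\to0$, there is $R=2^jr_n$ with $\delta(R)-\delta(2R)\ge\delta R^{-\eta}$. Then $R\to\infty$ and $Z\ge c\,\delta R^{2-\eta}$. Using also the second claim of Lemma~\ref{lem:far}, we obtain
\begin{equation}\label{shell}
Z/E\ge cR^{(2-\eta)(1-k/2)},\qquad g(R)\ge c\,\delta R^{1-\bar\kappa-\eta}\ge\delta R^{-2}.
\end{equation}

Fix an integer $N$ with $2/N<\eta(3-\bar\kappa)$, and let $L_i=24^iR^\eta$ for $0\le i\le N$. Since $6L_i=L_{i+1}/4$ and $4R_2\le L_i\le R$,
\[
\prod_{i<N}\frac{g(L_i/4)}{g(6L_i)}=\frac{g(L_0/4)}{g(L_N/4)}\le\frac{\delta}{g(R)}\le R^2 .
\]
So some $L=L_i$ with $i<N$ satisfies $g(L/4)\le R^{2/N}g(6L)$. For this $L$, the middle term in Lemma~\ref{lem:chord} is $o(g(6L))$. Using $g(6L)\ge g(R)$, Young's inequality and \eqref{shell}, we get
\[
\mathcal A\le CL\sqrt{\delta I}-c\,g(R)\le\frac{CL^2\delta}{g(R)}\,I\le CR^{\bar\kappa-1+3\eta}I\le C(Z/E)^\vartheta I .
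\]
The constant does not depend on $n$. This contradiction proves \eqref{ode}.

Now consider a solution and let $E_1=E(\rho_1)$. Once $E$ vanishes, the solution equals $\rho_*$. Until then, \eqref{ode} gives
\[
\frac d{dt}(E_1+Z)^{1-\vartheta}\le CE^{-\vartheta}I,\qquad t\ge1 .
\]
By \eqref{edi}, $\int I\,dt\le2^{-j}E_1$ over the times when $2^{-j-1}E_1<E\le2^{-j}E_1$. Since $\vartheta<1$, summing over $j$ shows that $E^{-\vartheta}I$ is integrable. Hence $Z$ is bounded.
\end{proof}

\begin{lemma}\label{lem:decay}
Every solution satisfies $\sup_{t\ge1}\rho_t(x)^{m-1}=o(|x|^{1-\kappa})$ as $|x|\to\infty$.
\end{lemma}

\begin{proof}
Call $\nu\ge0$ admissible if $\sup_{t\ge1}\rho_t(x)=O(|x|^{-\nu})$. The value $0$ is admissible. We show how to improve an admissible $\nu$.

Let $R$ be large. By Proposition~\ref{prop:moment}, the mass outside $B_{R/2}$ is at most $\mu:=CR^{-2}$. For $|x|>R$, split the integral defining $\nabla V_{\rho_t}(x)$ at the distances $\eps=R^{-(2-\nu)_+/d}$ and $R/2$. This gives
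\[
|\nabla V_{\rho_t}(x)|\le C\big(R^{-\nu}\eps^{d-\beta}+R^{-2}\eps^{-\beta}+R^{-\kappa}\big)\le CR^{-\omega},\qquad\omega=\omega(\nu):=\min\Big\{\kappa,\,2-\frac\beta d(2-\nu)_+\Big\}.
\]
Let $0\le\chi\le1$ vanish on $B_R$ and equal $1$ outside $B_{2R}$, with $|\nabla\chi|\le C/R$. Fix $q\ge m+1$, $s=q+m-1$ and $j=2s$. Put $y(t)=\int\rho^q\chi^j$ and $u=\rho^{s/2}\chi^{j/2}$. Testing \eqref{pde} with $\rho^{q-1}\chi^j$ and using Young's inequality yields
\[
y'\le-c\int|\nabla u|^2+C\int\big(R^{-2}\rho^s+R^{-2\omega}\rho^{s-2(m-1)}\big)\chi^{j-2}.
\]
Define $H(t)$ by $\int u^2=\mu H^{s-1}$. H\"older's inequality for the measure $\rho\mathbf 1_{B_R^c}\,dx$ gives
\[
\int u\le\mu H^{s/2-1},\qquad\int\rho^l\chi^{j-2}\le\mu H^{l-1}\quad\text{for }1\le l\le s-1 .
\]
In particular $y\le\mu H^{q-1}$. Nash's inequality $\|u\|_2^{2+4/d}\le C\|\nabla u\|_2^2\|u\|_1^{4/d}$ and the bound $\rho^s\le C\rho^{s-1}$ now give
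\[
y'\le\mu H^{s-1}\Big(-c\,(HR^2)^{2/d}+C(HR^2)^{-1}+CR^{-2\omega}H^{-2(m-1)}\Big).
\]
The right side is negative once $H\ge CR^{-\nu'}$, where
\[
\nu'=\frac{d\,\omega+2}{d(m-1)+1}\le2 .
\]
For large $R$ we have $y(1)=0$, so $y(t)\le CR^{-\nu'(q-1)}$ for all $t\ge1$. By \eqref{pointwise} with $q$ large, every exponent in $[0,\nu')$ is admissible.

Let $\nu_*$ be the supremum of the admissible exponents and $\sigma=(m-1)\nu_*$. We must show $\sigma>\kappa-1$. This is clear if $\nu_*\ge2$. Otherwise, the improvement above gives $d\sigma+\nu_*\ge d\,\omega(\nu_*)+2$. If $\omega(\nu_*)=\kappa$, then $\sigma\ge\kappa$. If not, then
\[
d\sigma\ge2d-(\beta-1)(2-\nu_*)\ge2d-2(\beta-1)_+>d(\kappa-1)
\]
by Assumption~\ref{as:long}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
By \eqref{edi}, $I(\rho_{t_n})\to0$ for some $t_n\to\infty$. The second moments are bounded, so Lemma~\ref{lem:ground}(iii) gives $\rho_{t_n}\to\rho_*$ along a subsequence. Since $W$ grows at most linearly, $E(\rho_{t_n})\to0$. Thus $E(\rho_t)\to0$, and the same lemma gives $\rho_t\to\rho_*$ in $L^1$.

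Next we bound all moments. Let $q\ge3$ and $\phi(x)=(|x|-R_2)_+^q$. Then
\[
\frac d{dt}\int\phi\rho=\int\rho^m\Delta\phi-\frac12\iint\big(\nabla\phi(x)-\nabla\phi(y)\big)\cdot\nabla W(x-y)\,\rho\rho .
\]
The last integrand is nonnegative because $\phi$ is convex. Keep only the pairs with one point in $B_{R_1}$, which has mass at least $M/2$ for large $t$. This gives
\[
\frac d{dt}\int\phi\rho\le\int_{|x|>R_2}\rho\,\big(\rho^{m-1}\Delta\phi-c\,|x|^{-\kappa}|\nabla\phi|\big).
\]
By Lemma~\ref{lem:decay}, the bracket is negative outside a fixed ball. By \eqref{annulus}, the right side is then at most $CI(\rho_t)$ for large $t$, which is integrable. So each moment is bounded in time. By \eqref{pointwise}, $\sup_{t\ge1}\rho_t(x)$ decays faster than any power of $|x|$.

Finally, let $R$ be large and $R\le|x|\le R+1$. Mass in $B_R$ contributes a nonnegative amount to $\partial_rV_{\rho_t}(x)$. Half of the total mass lies in a fixed ball and contributes at least $cR^{-\kappa}$. The contribution of the mass outside $B_R$, and the pressure on $\partial B_R$, decay faster than any power of $R$. These bounds are uniform in $t\ge1$. Hence Lemma~\ref{lem:sol}(iii) applies for large $R$, with $b$ a small multiple of $R^{-\kappa}$ and any $T$. The support is uniformly bounded, and Theorem~\ref{thm:rate}(i) gives \eqref{rate}.
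\end{proof}

\end{document}
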